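\documentclass{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\newtheorem{dfn}[rmk]{Definition}
\newtheorem{rec}[rmk]{Recollection}
\newtheorem{cons}[rmk]{Construction}
\theoremstyle{plain}
\newtheorem{thm}[rmk]{Theorem}
\newtheorem{prop}[rmk]{Proposition}
\newtheorem{lem}[rmk]{Lemma}
\newtheorem{cor}[rmk]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hahn}{Hahn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\gr}{gr}
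\DeclareMathOperator{\Tor}{Tor}

\title{The Nullstellensatz at infinite height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every non-zero $\E_\infty$-algebra over $\F_p$ maps to an explicit algebra $\cE(L)$, which takes the place of Lubin--Tate theory at infinite height. The space of such maps is corepresented by a perfect algebra, whose homotopy groups we compute. As an application we classify the thick subcategories of compact modules over any $\E_\infty$-$\F_p$-algebra with finitely generated homotopy ring.
\end{abstract}

\tableofcontents
\vspace{5mm}

In this article we construct the geometric points of an arbitrary commutative $\F_p$-algebra in spectra.

At finite height this was done by Burklund--Schlank--Yuan \cite{BSY}: every non-zero $T(n)$-local commutative algebra maps to the Lubin--Tate theory of an algebraically closed field. In characteristic $p$ the Dyer--Lashof operations tie nilpotent classes to invertible ones, and the naive analogue is false. For each odd $p$, Riedel \cite{Rie} has found a non-zero commutative $\F_p$-algebra with no $\E_2$-map to an algebra whose $\pi_0$ is a field. On the positive side, he maps every non-zero commutative $\F_2$-algebra to a graded field, and Burklund--Subramanian \cite{BS} show that discrete fields suffice for \emph{perfect} algebras, those on which $Q^0$ is invertible.

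We will see that the perfect algebras of \cite{BS} govern the points of all commutative $\F_p$-algebras, with no connectivity or finiteness hypothesis.

\subsection*{Points}

Let $L$ be an algebraically closed field of characteristic $p$. Take the cochains of the group scheme $\lim_n\alpha_{p^n}$ over $L$, invert a class $t$ and complete. The result is a commutative $\F_p$-algebra $\cE(L)$ with
\[ \pi_*\cE(L)\cong L[t^{\pm1}][[t_1,t_2,\dots]]\,\widehat\otimes\,\Lambda(\epsilon_1,\epsilon_2,\dots),\qquad |t|=|t_j|=-2,\quad|\epsilon_j|=-1. \]
A Lubin--Tate theory has an associative residue field, Morava $K$-theory. Likewise $\cE(L)$ has an $\E_1$-map to the Tate construction $L^{tC_p}$. A \emph{point} of $R$ is a map of commutative $\F_p$-algebras $R\to\cE(L)$.

\begin{thm}[Nullstellensatz]\label{thm:A}
Every non-zero commutative $\F_p$-algebra $R$ has a point. More precisely, for every non-zero compact $R$-module $X$ there is a point $R\to\cE(L)$ with $X\otimes_RL^{tC_p}\neq0$.
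\end{thm}

For the cochains of a finite group scheme, the role of the maps to $L^{tC_p}$ is played by the $\pi$-points of Friedlander--Pevtsova \cite{FP}. Our choice of $\cE(L)$ was suggested by the one-parameter subgroups of \cite{SFB}. The proposal that $L^{tC_p}$ should count as a field is due to \cite{BKS}. With this convention every commutative ring spectrum has a residue field.

\begin{cor}\label{cor:cells}
Every non-zero commutative ring spectrum $R$ admits an $\E_1$-map to a rational graded field or to some $L^{tC_p}$. In particular, $R^{\oplus n}$ is not a retract of a module with fewer than $n$ cells.
\end{cor}

Riedel \cite{Rie} obtained the bound on cells when $2$ is not invertible in $R$. His example shows that $\E_1$ cannot be replaced by $\E_2$.

\subsection*{Moduli of points}

The definition of $\cE(A)$ makes sense for any perfect algebra $A$, and points vary in perfect families.

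\begin{thm}\label{thm:B}
The functor $\cE:\CAlg^\sharp_{\F_p}\to\CAlg_{\F_p}$ has a left adjoint $T$, and there is a natural isomorphism
\[ \pi_*TR\cong\colim\left((\pi_*R)[t^{\pm1}]\xrightarrow{Q^0}(\pi_*R)[t^{\pm1}]\xrightarrow{Q^0}\cdots\right),\qquad Q^0(xt^c)=Q^c(x)\,t^{pc}. \]
In particular, $\pi_0TR$ is the perfection of the ring $\bigoplus_i\pi_{2i}R$.
\end{thm}

This is an analogue of Lannes' theory of maps out of $BV$ \cite{Lan,Mor} in which the cochains of a space are replaced by any commutative $\F_p$-algebra. The formula is modelled on Carlsson's injective unstable modules \cite{Car}, and the inductions in the proof on those of \cite{LZ,Lan}.

\subsection*{Thick subcategories}

It follows from \ref{thm:A} that, over any $R$, thick subcategories of compact modules are determined by points (\ref{cor:thick}). Under a finiteness hypothesis, \ref{thm:B} lets us list the points.

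\begin{thm}\label{thm:C}
Let $R$ be a commutative $\F_p$-algebra such that $\pi_*R$ is noetherian and $F$-finite,\footnote{That is, finite over the subring generated by $p$-th powers of even classes.} for example finitely generated over a perfect field. Then support gives a bijection between the thick subcategories of compact $R$-modules and the specialization closed sets of homogeneous primes of $\pi_*R$.
\end{thm}

The rational counterpart is a theorem of Mathew \cite{Mat}, proved by constructing commutative residue fields. In characteristic $p$ the prototypes are the cochains of finite groups \cite{BCR} and of finite group schemes \cite{BIKP}, where the proofs use the group.

The analogy with \cite{BSY} has two limits. First, $\cE(L)$ is not nullstellensatzian in the categorical sense. This cannot be helped, since nullstellensatzians do not detect compact modules (\ref{rmk:null}). Second, we prove that points detect compact modules, but not that they detect nilpotence of maps.

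\section*{Notation and conventions}

\begin{enumerate}
\item Commutative means $\E_\infty$, and categories are $\infty$-categories. We write $\CAlg^\sharp_{\F_p}$ for the category of perfect algebras and $R\{x_n\}$ for the free commutative $R$-algebra on a class of degree $n$. Unadorned tensor products are over $\F_p$.
\item $L$ and $L'$ denote algebraically closed fields of characteristic $p$.
\item Formulas are written for odd $p$. For $p=2$, omit Bocksteins and the classes $\epsilon_j$, regard every class as even, and drop the factors of $2$ from degree formulas. Thus $|Q^i|=i$ and $|t|=|t_j|=-1$.
\item Elements of graded objects are homogeneous.
\end{enumerate}

\section{Moduli of points}

In this section we construct $\cE$, establish its two basic properties (cofreeness and a Nakayama lemma) and prove \ref{thm:B}.

\subsection{Dyer--Lashof operations}

\begin{rec}[{\cite{BMMS}, \cite[\S1.1]{BS}}]\label{rec:DL}
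A \emph{DL module} is a graded $\F_p$-vector space with linear operations $\beta^\delta Q^i$ of degree $2(p-1)i-\delta$, for $\delta\in\{0,1\}$ and $i\in\Z$. These satisfy the Adem relations, and $\beta^\delta Q^ix=0$ for $2i-\delta<|x|$. Tensor products are formed using the Cartan formula. A \emph{DL algebra} is a commutative algebra in DL modules with $Q^ix=x^p$ for $|x|=2i$. Homotopy groups give a functor $\pi_\star$ from $\CAlg_{\F_p}$ to DL algebras which preserves coproducts, filtered colimits and free objects.

Put $Q_jx=Q^{(|x|+j)/2}x$. The free DL module $\fF(n)$ on $x_n$ has the basis
\begin{equation}\label{eq:basis}
\beta^{\delta_\ell}Q_{j_\ell}\cdots\beta^{\delta_1}Q_{j_1}x_n,\qquad j_{k+1}\le j_k-\delta_k,\quad \delta_\ell\le j_\ell,
\end{equation}
where $j_1\equiv n$ and $j_{k+1}\equiv j_k-\delta_k$ modulo $2$. The ring $\pi_*\F_p\{x_n\}$ is free graded commutative on the basis elements with $\ell=0$ or $j_\ell>0$. We call these the \emph{generators}.
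\end{rec}

\begin{rec}[{\cite[\S\S1.2--1.4]{BS}}]\label{rec:perf}
A DL module, DL algebra or commutative $\F_p$-algebra is \emph{perfect} if $Q^0$ acts bijectively. We use the following results of Burklund--Subramanian.
\begin{enumerate}
\item $\beta^\delta Q^k(Q^0)^k=0$ for $k>0$. Perfect DL modules lie in degrees $\le0$ and are closed under limits, colimits and tensor products. The free one on $x_n$, written $\fF(n)^\sharp$, is the colimit of $\fF(n)$ along $x_n\mapsto Q^0x_n$.
\item $\CAlg^\sharp_{\F_p}$ is presentable and closed under limits and colimits in $\CAlg_{\F_p}$. The functor $\pi_\star$ sends free perfect algebras to free perfect DL algebras.
\item A perfect algebra $A$ is determined, fully faithfully, by the functor $\Map(A,-)$ on discrete perfect algebras. If $A\ne0$, then $A$ maps to some $L$.
\item If $A$ is perfect and $\pi_0A$ is a field, then $L\otimes_AL'\ne0$ for any maps $A\to L$ and $A\to L'$. (In the terminology of \cite{BS}, these maps are hf covers.)
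\end{enumerate}
\end{rec}

We write $\lambda$ for the lowest operation that instability allows: $\lambda x=Q_0x$ for $x$ even and $\lambda x=\beta Q_1x$ for $x$ odd. It takes degree $n$ to degree $pn$, respectively $pn+p-2$. This function of $n$ is injective, takes even values and strictly decreases negative degrees.

\begin{lem}\label{lem:lambda}
The operation $\lambda$ has the following properties.
\begin{enumerate}
\item $\lambda Q^0=Q^0\lambda$.
\item $\lambda(x\otimes y)=\pm\lambda x\otimes\lambda y$, unless $x$ and $y$ are both odd, in which case it is zero.
\item $\lambda$ is injective on $\fF(n)$, and its image is the kernel of the surjection $\fF(n)\to\Sigma^{-1}\fF(n+1)$. The same holds for $\fF(n)^\sharp$.
\item For any DL module $M$, the image $\lambda M$ is a submodule and $M/\lambda M$ is the desuspension of a DL module.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear in degrees $\ge0$. In a negative degree $\lambda=\beta^\delta Q^i$ with $i\le0$. The Adem relation writes $Q^0\beta^\delta Q^i$ as $\beta^\delta Q^iQ^0$ plus multiples of $\beta^{\delta-s}Q^{i-k}\beta^sQ^k$ with $k>0$, and the latter vanish by instability. Part (2) is the Cartan formula together with instability.

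The surjection in (3) lowers each $j_k$ in \eqref{eq:basis} by one. It therefore kills exactly the basis elements with $\delta_\ell=j_\ell$, which are the images under $\lambda$ of the basis. The perfect case follows by passing to the colimit. Part (4) follows from (3), since $M$ is a quotient of a free module.
\end{proof}

\subsection{The algebra $\cE$}

\begin{cons}\label{cons:C}
Let $\cO=\F_p[z^{1/p^\infty}]/(z)$, a Hopf algebra with each $z_j=z^{1/p^j}$ primitive. Grade it by \emph{weight} in $\Z[1/p]$, with $z$ of weight $1$. Let $\cC$ be the totalization of the cosimplicial commutative ring $\cO^{\otimes\bullet}$. It is a weight graded commutative $\F_p$-algebra whose underlying $\E_1$-algebra is the cobar complex of $\cO$.

As a coalgebra $\cO=\bigotimes_{j\ge1}\cO_j$, where $\cO_j$ is spanned by $1,z_j,\dots,z_j^{p-1}$ and is dual to $\F_p[C_p]$. Hence
\[ \pi_*\cC=\F_p[t_0,t_1,\dots]\otimes\Lambda(\epsilon_1,\epsilon_2,\dots),\qquad \epsilon_j=[z_j],\quad t_{j-1}=\sum_{0<i<p}\tfrac1p\tbinom pi[z_j^i|z_j^{p-i}], \]
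with $t_j$ and $\epsilon_j$ of weight $p^{-j}$.\footnote{For $p=2$ we have $t_{j-1}=[z_j]$ and we give $z$ weight $2$.} On a cobar complex $Q^0$ is induced by the frobenius, and $\beta Q^0[z_j]$ is given by the displayed sum \cite[\S11]{May}. So, up to non-zero scalars and with $\epsilon_0=t_{-1}=0$,
\[ Q^0\epsilon_j=\epsilon_{j-1},\qquad\beta Q^0\epsilon_j=t_{j-1},\qquad Q^0t_j=t_{j-1},\qquad Q^{-1}t_j=t_j^p. \]
Operations multiply weights by $p$. All other operations on these classes vanish by instability or for reasons of degree and weight. In particular $\beta^\delta Q^i=0$ on $\pi_*\cC$ for $i>0$. Setting $t=t_0$, in $\pi_*\cC[t^{-1}]$ we have
\begin{equation}\label{eq:t}
\beta^\delta Q^i(t^cf)=t^{pc}\beta^\delta Q^{i+c}f.
\end{equation}
\end{cons}

A \emph{monomial} is a basis element $m=t^c\prod_{j\ge1}t_j^{a_j}\epsilon_j^{\delta_j}$ of $\pi_*\cC[t^{-1}]$. The \emph{defect} of a class of degree $n$ and weight $w$ is $-n-2w$. The class $t$ has defect $0$. For $j\ge1$ the classes $t_j$ and $\epsilon_j$ have defects $2-2p^{-j}$ and $1-2p^{-j}$, which are positive and increase with $j$. By Neumann's lemma \cite{Neu}, the defects of monomials form a well-ordered set, and there are finitely many monomials of each degree and weight.

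\begin{cons}\label{cons:E}
For a weight graded vector space $V$, let $\Hahn(V)\subseteq\prod_wV_w$ consist of the elements whose support contains no infinite increasing sequence. This functor is exact, and multiplication of Hahn series makes it lax symmetric monoidal. It thus induces a lax symmetric monoidal functor on derived categories \cite[Prop.~A.5]{NS}. For a perfect algebra $A$ we define
\[ \cE(A)\coloneqq\Hahn\left(A\otimes\cC[t^{-1}]\right). \]
As $A$ is coconnective, the remarks above show that the support condition is vacuous on homotopy groups, and that in each degree and weight only finitely many monomials contribute. So on underlying modules
\begin{equation}\label{eq:prod}
\cE(A)\cong\prod_m\Sigma^{|m|}A,
\end{equation}
naturally in $A$. We write classes as series $x=\sum_mx_mm$ with $x_m\in\pi_*A$. Operations are computed termwise, because they are additive and each weight of $x^{\otimes p}$ involves finitely many weights of $x$.

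The same formulas define a lax symmetric monoidal functor $\cE(N)=\prod_mN\cdot m$ from perfect DL modules to DL modules, and $\pi_\star\cE(A)=\cE(\pi_\star A)$.
\end{cons}

\begin{dfn}
A \emph{marking} of a graded ring is a graded ring map to some $L[t^{\pm1}]$. Discarding the monomials other than powers of $t$ defines a marking $\varphi$ of $\pi_*\cE(L)$. Composing with $\varphi$, each point of $R$ determines a marking of $\pi_*R$.
\end{dfn}

\begin{rmk}\label{rmk:rescale}
A class $x\in\pi_*\cE(L)$ with $\varphi(x)\ne0$ is invertible, since geometric series converge by Neumann's lemma.

Each $c\in L^\times$ acts on $\cE(L)$ by scaling weight $w$ by $c^w$. Two markings with the same kernel become equal after enlarging their fields and rescaling one of them. Indeed, both factor through a graded field $\kappa$ or $\kappa[s^{\pm1}]$. We embed the two fields in a common extension of $\kappa$ and then choose $c$ to match the images of $s$.
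\end{rmk}

\subsection{Cofreeness}

The homotopy ring of a Lubin--Tate theory is cofree for its power operations \cite{BSY,Rez}. The same is true of $\cE(L)$. The counting below is a form of Madsen's description of the dual Dyer--Lashof algebra \cite{Mad}.

\begin{lem}\label{lem:matrix}
Let $g$ range over the even generators of $\pi_*\F_p\{x_n\}$ and $m$ over the monomials of degree $n$. Let $\langle g,m\rangle\in\F_p$ be the coefficient of the power of $t$ in $g(m)$. This matrix is block diagonal with finite invertible blocks.
\end{lem}

\begin{proof}
Give a generator $g$ of length $\ell$ the weight $-|g|/2p^\ell$. Then $\langle g,m\rangle=0$ unless $g$ and $m$ have the same weight.

Next we show that the blocks are square. Given an even generator \eqref{eq:basis}, put $j_{\ell+1}=0$ and $2a_k=j_k-\delta_k-j_{k+1}$. Sending it to the monomial $m=t^c\prod t_k^{a_k}\epsilon_k^{\delta_k}$ of degree $n$ is a bijection. The defect of $m$ is
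\[ \nu=j_1-2\sum_{k\ge1}(a_k+\delta_k)p^{-k}. \]
The operation $\beta^{\delta_1}Q_{j_1}$ changes this to
\[ p\nu-(p-1)j_1+\delta_1=j_2-2\sum_{k\ge2}(a_k+\delta_k)p^{1-k}. \]
After $\ell$ steps the defect is zero, so the bijection preserves weights.

It remains to see that the blocks are injective. For this it suffices to show that some composite of operations takes a given $0\ne f\in\pi_*\cC[t^{-1}]$ to a non-zero multiple of a power of $t$. Suppose that $f$ involves only $t$ and the $t_j,\epsilon_j$ with $1\le j\le\ell$. Write $f=\sum_ct^cf_c$ with the $f_c$ free of $t$, and take the least $c$ with $f_c\ne0$. By \eqref{eq:t},
\[ \beta^\delta Q^{-c}f=t^{pc}\beta^\delta Q^0f_c. \]
Let $e$ be an exterior variable. On $\pi_*\cC$ the map $Q^0+e\beta Q^0$ is a ring homomorphism. Up to scalars it sends $t_j\mapsto t_{j-1}$ and $\epsilon_j\mapsto\epsilon_{j-1}+et_{j-1}$, so it is injective on the subring generated by the classes with $j\ge1$. Hence one of $Q^{-c}f$ and $\beta Q^{-c}f$ is non-zero. It involves only indices $j<\ell$, and we conclude by induction.
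\end{proof}

\begin{prop}\label{prop:cofree}
For a DL algebra $B$, composition with $\varphi$ identifies DL algebra maps $B\to\pi_\star\cE(L)$ with markings $B\to L[t^{\pm1}]$.
\end{prop}

\begin{proof}
Coproducts and reflexive coequalizers of DL algebras are computed in graded commutative rings, so we may take $B$ free on $x_n$. A marking is then an arbitrary function from even generators to $L$. The series $\sum y_mm$ gives the function $g\mapsto(\sum_m\langle g,m\rangle y_m)^{p^\ell}$, where $\ell$ is the length of $g$. Now apply \ref{lem:matrix}.
\end{proof}

\subsection{The residue algebra}

\begin{cons}
Let $\cC_1$ and $\cC'$ be the cobar complexes of $\cO_1$ and $\bigotimes_{j\ge2}\cO_j$. The Eilenberg--Zilber theorem gives an isomorphism of weight graded $\E_1$-algebras $\cC[t^{-1}]\cong\cC_1[t^{-1}]\otimes\cC'$. The first factor has a single weight in each degree, and its underlying $\E_1$-algebra is $\F_p^{tC_p}$. For a discrete perfect algebra $A$, the augmentation of $\cC'$ therefore induces a natural $\E_1$-map
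\[ \cE(A)\to A\otimes\F_p^{tC_p}=A^{tC_p}. \]
\end{cons}

\begin{lem}\label{lem:nakayama}
Let $A$ be discrete and perfect and let $X$ be a compact $\cE(A)$-module. If $X\otimes_{\cE(A)}L^{tC_p}=0$ for every $A\to L$, then $X=0$.
\end{lem}

\begin{proof}
First we show that the compact $A^{tC_p}$-module $Y=X\otimes_{\cE(A)}A^{tC_p}$ vanishes. If not, compactness and Zorn's lemma give an ideal $\mathfrak a$ maximal with $Y'=Y\otimes_AA/\mathfrak a\ne0$. For $f\notin\mathfrak a$, the cofiber of $f$ on $A/\mathfrak a$ is an extension of two $A/(\mathfrak a,f)$-modules, so $f$ acts invertibly on $Y'$. Thus $\mathfrak a$ is prime and $Y'=Y\otimes_A\kappa(\mathfrak a)$, contrary to hypothesis.

Now filter the cobar complex $\cC'$ by cohomological degree. This induces a decreasing filtration of $\cE(A)$ by $\cE(A)$-modules. Its graded pieces are restricted from $A^{tC_p}$, so they are annihilated by $X$. The homotopy groups of the filtration are pro-isomorphic to the tower of products over the monomials whose $\cC'$-factor has cohomological degree at least $n$. This tower has vanishing $\lim$ and $\lim^1$, so the filtration is complete. Since tensoring with $X$ preserves limits, $X=0$.
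\end{proof}

In particular, whether a point annihilates a given compact module does not change when $L$ is enlarged.

\subsection{The Lannes functor}

By \eqref{eq:prod} the functor $\cE$ is accessible and preserves limits, both on perfect algebras and on perfect DL modules. We write $T$ for either left adjoint. For a DL module $M$, let $M[t^{\pm1}]=M\otimes\F_p[t^{\pm1}]$, with operations given by \eqref{eq:t}, and let $\tau M$ be the colimit of $M[t^{\pm1}]$ along $Q^0$. The functor $\tau$ is exact and vanishes in positive degrees.

\begin{prop}\label{prop:T}
There is a natural isomorphism $\theta:\tau M\to TM$. The functor $T$ on DL modules is exact and symmetric monoidal, and it takes DL algebras to perfect DL algebras.
\end{prop}

\begin{proof}
\textit{Part (a): construction of $\theta$.}
Extend the unit $t$-linearly to a map of DL modules $M[t^{\pm1}]\to\cE(TM)$. Let $\gamma(x)\in TM$ be the coefficient of the monomial $1$ in the image of $x$. The map $\gamma$ factors through the projection to weight zero, $TM\otimes C_0$, which is a map of DL modules. Here $C_0$ is spanned by $1$ and by monomials of negative degree. So \ref{lem:lambda}(2) gives $\gamma\lambda=\lambda\gamma$.

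Let $y\in TM\otimes C_0$ have degree $-j$ and lie in the image of $(Q^0)^j$. Then $Q^ky=0$ for all $k>0$, by \ref{rec:perf}(1) if $k\le j$ and by degree if $k>j$. Positive operations vanish on $TM$, so the Cartan formula reads
\[ Q^ky=\sum_{i\ge k}(Q^{k-i}\otimes1)(1\otimes Q^i)y. \]
Since $Q^0\otimes1$ is injective, descending induction gives $(1\otimes Q^k)y=0$ for $k>0$. Hence $Q^0y=(Q^0\otimes Q^0)y$, and $\gamma Q^0y=Q^0\gamma y$. It follows that $(Q^0)^{-N}\gamma((Q^0)^Nx)$ is independent of $N\gg0$. This defines $\theta$. It commutes with $Q^0$, with $\lambda$ and with the canonical map $T\Sigma^{-1}\to\Sigma^{-1}T$.

\textit{Part (b): $\theta$ is an isomorphism.}
Both functors preserve colimits, so we may take $M=\fF(n)$. Then $T\fF(n)$ is the free perfect module on the coefficients $x_m$, of degree $n-|m|$, of the image of $x_n$. We treat all $n$ at once, by induction on the degree $-j$.

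In degree $0$ both sides are free $\F_p[(Q^0)^{\pm1}]$-modules. The source is the colimit of the even part of $\fF(n)$ along $\lambda$, so it is free on the even generators $g$. The target is free on the $x_m$ with $|m|=n$. We have $\theta(g)=(Q^0)^\ell\sum_m\langle g,m\rangle x_m$, and \ref{lem:matrix} applies.

For $j>0$ we use the sequences
\begin{gather*}
0\to\tau\fF(n)\xrightarrow{\lambda}\tau\fF(n)\to\Sigma^{-1}\tau\fF(n+1)\to0,\\
0\to T\fF(n)\xrightarrow{\lambda}T\fF(n)\to\Sigma^{-1}T\fF(n+1)\to0.
\end{gather*}
The second is exact by \ref{lem:lambda}(3). For the first we need in addition that $\lambda:\tau\fF(n)\to\tau(\lambda\fF(n))$ is bijective. This holds because $\lambda$ identifies $\fF(n)[t^{\pm1}]$ with $(\lambda\fF(n))[t^{\pm p}]$, and $Q^0$ carries $(\lambda\fF(n))[t^{\pm1}]$ into that subspace. The map $\theta$ takes the first sequence to the second. With the middle term in degree $-j$, the outer terms involve only degrees $>-j$, so the five lemma completes the induction.

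In particular, $T$ is exact and commutes with $\Sigma^{-1}$.

\textit{Part (c): tensor products.}
We have $T\F_p=\F_p$ by (b). Consider the natural map $\mu:T(M\otimes M')\to TM\otimes TM'$. In degree $0$ the functor $T$ is the colimit of the even part along $\lambda$, and $\mu\gamma(x\otimes x')=\gamma(x)\otimes\gamma(x')$ for $x,x'$ of degree $0$. So $\mu$ is an isomorphism in degree $0$ by \ref{lem:lambda}(2).

Suppose that $\mu$ is always an isomorphism in degrees $>-j$. Then it is one in degree $-j$ whenever $M$ or $M'$ is a desuspension. By exactness and \ref{lem:lambda}(4), we may replace $M$ and $M'$ by $\lambda^{N+1}M$ and $\lambda^{N+1}M'$. These lie in degrees divisible by $p^N$. The functor $\tau$ preserves this property, because the image of $(Q^0)^N$ involves only powers of $t^{p^N}$. For $p^N>j$, source and target of $\mu$ therefore both vanish in degree $-j$.

\textit{Part (d): algebras.}
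For a DL algebra $B$, part (c) makes $TB$ a commutative algebra in perfect DL modules and makes $B[t^{\pm1}]\to\cE(TB)$ a ring map. We must check that $\lambda a=a^p$ for even $a\in TB$. Since $Q^0$ is a ring automorphism of $TB$ commuting with $\lambda$, by (b) we may assume $a=\gamma(x)$. Then $\lambda a=\gamma(\lambda x)=\gamma(x^p)=a^p$, as $p$-th powers of series are computed termwise.
\end{proof}

It follows that $T$ is also left adjoint to $\cE$ as a functor from DL algebras to perfect DL algebras.

\begin{proof}[Proof (of \ref{thm:B}).]
The unit $R\to\cE(TR)$ induces a natural map of DL algebras $T\pi_\star R\to\pi_\star TR$. By \ref{prop:T} it suffices to show that this is an isomorphism. Suppose first that $R$ is free. By \eqref{eq:prod}, $TR$ is the free perfect algebra on the coefficients of the generating classes. The source is the free perfect DL algebra on the same coefficients, so \ref{rec:perf}(2) applies.

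In general, let $P_\bullet\to R$ be the bar resolution for the forgetful functor to $\F_p$-modules. Each $P_s$ is free and $\pi_\star P_\bullet\to\pi_\star R$ is a resolution. By exactness, $\pi_\star TP_\bullet=T\pi_\star P_\bullet$ is a resolution of $T\pi_\star R$. The spectral sequence for $TR=|TP_\bullet|$ therefore collapses onto $T\pi_\star R$.
\end{proof}

\section{Algebras via points}

If $R\ne0$ then $\pi_0TR\ne0$, so $R$ has a point by \ref{rec:perf}(3). To find a point at which a given module survives takes more work. We first map $R$ to an algebra with the same homotopy as $\cE(L)$, by a small object argument in the manner of \cite{BSY}. We then compare such algebras with actual points by obstruction theory.

We use one construction repeatedly. Let $S$ be commutative, let $C$ be an $\E_1$-$S$-algebra and let $g\in\pi_*S$ be even. To \emph{cut $C$ by $g$} is to replace it by $C\otimes_S\End_S(S/g)$. In the result $g^2=0$, and the result is non-zero exactly when $C/g\ne0$. To cut by a family of classes we take a filtered colimit. Recall that a filtered colimit of non-zero algebras is non-zero.

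\subsection{Killing nilpotents}

A nilpotent class cannot always be killed, as an operation may take it to a unit. We show that if all operations on it are nilpotent, then it can.

\begin{prop}\label{prop:kill}
Let $P=\F_p\{x_n\}$ and let $C$ be a non-zero $\E_1$-$P$-algebra in which every generator of $\pi_*P$ is nilpotent. Then $C\otimes_P\F_p\ne0$.
\end{prop}

Grade $P$ by arity. The \emph{size} of a class of degree $d$ and arity $a$ is $d+(1-n)a$. Thus $x_n$ has size $1$, and $\beta^\delta Q_j$ takes size $s$ to size $ps+(p-1)j-\delta$. The generators have positive size, and there are finitely many of each size.

\begin{lem}\label{lem:Z}
Let $Z$ be the tensor product over $P$ of the modules $P/g^2$, for $g$ an even generator. It has a decreasing filtration $Z=Z^0\leftarrow Z^1\leftarrow\cdots$ by graded $P$-modules such that
\begin{enumerate}
\item each $\gr^dZ$ is a sum of shifts of $\F_p$, and
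\item $\pi_*Z^d$ lies in sizes $\ge s(d)$, where $s(d)/d\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\eta$ is an odd generator, then $\lambda\eta$ is an even generator. Partition the generators into \emph{blocks}: the pairs $\{\eta,\lambda\eta\}$ and the remaining singletons.

We claim that for each block the quotient of $\pi_*P$ by that block is realized by a graded module under $P$. For $\{g\}$ take $P/g$. For a pair, let $\Omega$ be the cobar complex of the dual of $\F_p[v]/v^p$, graded so that its bottom class has degree $|\eta|$ and arity $1$. As an $\E_1$-algebra it has one cell in each of the arities $1,\dots,p-1$. Its homotopy ring is $\Lambda(\eta)\otimes\F_p[b]$, where $b$ is the $p$-fold Massey power of $\eta$. The free commutative algebra on an odd class vanishes in arities $2,\dots,p-1$, so we obtain $\E_1$-maps $\Omega\to\F_p\{\eta\}\to P$. The image of $b$ is a non-zero multiple of $\lambda\eta$ by Kochman's formula \cite{Koc}.\footnote{The formula is proved there in positive degrees. The general case follows by shearing the arity grading by an even amount, which is a symmetric monoidal equivalence.} Thus $\pi_*P$ is free over $\pi_*\Omega$, and $P\otimes_\Omega\F_p$ is the desired module.

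Let $g$ be the even generator of a block. The map from $P$ to the module just constructed factors through $P/g$, and $P/g^2$ is an extension of two copies of $P/g$. So $P/g^2$ has a decreasing filtration with at most four graded pieces. The homotopy of each piece is the quotient of $\pi_*P$ by the block, shifted by $1,g$ or by $1,\eta,g,\eta g$.

Give $Z$ the tensor product filtration. By the K\"unneth formula, a tensor product of one graded piece from each block, almost all of them unshifted, has homotopy $\F_p$ in a single degree and arity. It is therefore a shift of $\F_p$, which proves (1). A graded piece in filtration $\ge d$ is shifted in at least $d/3$ blocks. So (2) holds with $s(d)$ the sum of the sizes of the $\lceil d/3\rceil$ smallest generators: first for each finite tensor product, where the filtration is finite, and then for the colimit.
\end{proof}

\begin{proof}[Proof (of \ref{prop:kill}).]
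After cutting $C$ by the even generators, we may assume that their squares vanish in $C$. Multiplying nullhomotopies then extends the unit $P\to C$ to a map of $P$-modules $Z\to C$.

Suppose that $C\otimes_P\F_p=0$. The fiber of $P\to\F_p$ is a filtered colimit of finite graded cell modules. So there is such a module $J$, with a map $J\to P$ that becomes null in $\F_p$, for which $1\in\pi_0C$ lifts to $C\otimes_PJ$. Multiplying lifts, $1$ lifts to $C\otimes_PJ^{\otimes d}$ for every $d$, where tensor powers are over $P$.

The map $J\otimes_P\gr^dZ\to\gr^dZ$ is null by \ref{lem:Z}(1). Hence $J\otimes_PZ^d\to Z^d$ lifts to $Z^{d+1}$, and inductively $J^{\otimes d}\to P\to Z$ lifts to $Z^d$. The sizes of the cells of $J^{\otimes d}$ grow at most linearly in $d$. For large $d$ this lift is therefore null, by \ref{lem:Z}(2). So $J^{\otimes d}\to C$ is null, and so is its $C$-linear extension. This forces $1=0$ in $C$.
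\end{proof}

\subsection{Cofree algebras}

\begin{dfn}
A commutative $\F_p$-algebra $K$ is \emph{cofree} if $\pi_\star K\cong\pi_\star\cE(L)$ as DL algebras for some $L$.
\end{dfn}

\begin{prop}\label{prop:hull}
Let $R\in\CAlg_{\F_p}$ and let $C$ be a non-zero $\E_1$-$R$-algebra. There is a map $R\to K$ with $K$ cofree and $C\otimes_RK\ne0$.
\end{prop}

\begin{proof}
Consider triples $(L,S,D)$, where $S$ is a commutative $R\otimes L$-algebra with a chosen unit $t\in\pi_{-2}S$, and $D$ is a non-zero $\E_1$-$S$-algebra under $C\otimes_RS$. Tensoring $R$ and $C$ with $\overline{\F}_p^{\,tC_p}$ gives one such triple. Call a triple \emph{marked} if, in $\pi_*D$, every even class of $\pi_*S$ differs by a nilpotent from an element of $L[t^{\pm1}]$. This determines a marking of $\pi_*S$, and so by \ref{prop:cofree} a map of DL algebras
\[ \psi:\pi_\star S\to\pi_\star\cE(L), \]
natural in the marked triple. Marked triples are closed under filtered colimits. We describe three ways of enlarging a triple.

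\textit{Part (a): every triple maps to a marked one.}
Let $g\in\pi_0S$. There are $L'\supseteq L$ and $c\in L'$ such that $g-c$ is not invertible on $D\otimes_LL'$. Indeed, if no $c\in L$ works, then $\pi_*D$ is a non-zero vector space over $L(g)$ and we can take $c$ transcendental. Extend scalars to $L'$ and cut by $g-c$. Doing this transfinitely for all $g\in\pi_0S$ yields a marked triple.

\textit{Part (b): any $y\in\pi_n\cE(L)$ can be added to the image of $\psi$.}
Base change to $S\{x_n\}$ and cut by the classes $g-\varphi(g(y))$, for $g$ an even generator. These form a regular sequence on $\pi_*D\otimes\pi_*\F_p\{x_n\}$ with non-zero quotients, so the result is non-zero. It is marked, and $\psi(x_n)=y$ by \ref{prop:cofree}.

\textit{Part (c): any $x\in\ker\psi$ can be killed.}
Let $P\to S$ classify $x$. Every generator maps into $\ker\psi$, and so is nilpotent in $D$. By \ref{prop:kill}, base change along $P\to\F_p$ gives a triple in which $x=0$. Now apply (a).

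Starting from a marked triple, apply (b) to every class of $\pi_*\cE(L)$ and (c) to every class of $\ker\psi$. Repeat this $\omega_1$ times, and let $(L,K,D)$ be the colimit. Then $\psi$ is injective. There are countably many monomials, so every class of $\pi_*\cE(L)$ has all its coefficients in the field of some earlier stage. Hence $\psi$ is surjective. Finally, $C\otimes_RK$ maps to the non-zero algebra $D$.
\end{proof}

We do not know whether a cofree algebra must be isomorphic to $\cE(L)$. It does share the following property of $\cE(L)$.

\begin{prop}\label{prop:extend}
Let $R\to R'$ be a map for which $TR\to TR'$ is an isomorphism. Then every map from $R$ to a cofree algebra $K$ extends over $R'$.
\end{prop}

\begin{proof}
Let $P_\bullet\to R'$ be the bar resolution for the forgetful functor from commutative $R$-algebras to $\F_p$-modules. We need a point in the totalization of $Y^\bullet=\Map_R(P_\bullet,K)$. Each $Y^s$ is an infinite loop space. By Bousfield's obstruction theory \cite[\S\S5--6]{Bou}, it suffices to find $b\in\pi^0\pi_0Y^\bullet$ with $\pi^{i+1}\pi_i(Y^\bullet,b)=0$ for all $i\ge1$.

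Put $A=T\pi_\star R$. By \ref{thm:B} we also have $A=T\pi_\star R'$. So, by exactness, $A_\bullet=T\pi_\star P_\bullet$ is a resolution of $A$ by free perfect DL algebras under $A$.

The set $\pi^0\pi_0Y^\bullet$ consists of the DL algebra maps $\pi_\star R'\to\pi_\star\cE(L)$ under $\pi_\star R$. By adjunction it has a single element $b$. The group $\pi_i(Y^s,b)$ consists of the lifts of $b$, under $\pi_\star R$, to maps
\[ \pi_\star P_s\to\pi_\star(K^{S^i})=\cE(L\oplus\Sigma^{-i}L). \]
By adjunction again, these are the lifts of $A_s\to L$ to $L\oplus\Sigma^{-i}L$ under $A$. Therefore $\pi^*\pi_i(Y^\bullet,b)$ is the Quillen cohomology of $A$ in the category of perfect DL algebras under $A$. This vanishes, as $A$ is initial.
\end{proof}

\subsection{The Nullstellensatz}

\begin{rec}[\cite{Nee}]\label{rec:loc}
A compact $R$-module $X$ determines an idempotent commutative $R$-algebra $R_X$, the finite localization away from $X$. A commutative $R$-algebra $S$ is an $R_X$-algebra exactly when $X\otimes_RS=0$. A compact module $Y$ satisfies $Y\otimes_RR_X=0$ exactly when it lies in the thick subcategory generated by $X$.
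\end{rec}

\begin{proof}[Proof (of \ref{thm:A}).]
Suppose that $X\otimes_RL^{tC_p}=0$ at every point. By \ref{lem:nakayama}, every map $R\to\cE(A)$ with $A$ discrete and perfect annihilates $X$, and so factors uniquely through $R_X$. Thus $TR\to TR_X$ is an isomorphism by \ref{rec:perf}(3).

Applying \ref{prop:hull} to $\End_R(X)$, we obtain a map $R\to K$ with $K$ cofree and $X\otimes_RK\ne0$. By \ref{prop:extend} this map factors through $R_X$, which is a contradiction.
\end{proof}

\begin{proof}[Proof (of \ref{cor:cells}).]
The May nilpotence theorem \cite{MNN} gives $R\otimes_{\mathbb S}\Z\ne0$. So $R$ has non-zero homology with coefficients in $\mathbb Q$ or in some $\F_p$. In the first case $R$ maps to an even periodic rational field by \cite{BSY}. In the second case apply \ref{thm:A} to $R\otimes_{\mathbb S}\F_p$. In either case, $\dim\pi_0+\dim\pi_1$ after base change is subadditive in cofiber sequences and takes the same finite non-zero value on every cell.
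\end{proof}

Recall from \cite{BSY} that a non-zero algebra $K$ is \emph{nullstellensatzian} if every non-zero compact $K$-algebra has a retraction to $K$. These can now be located inside $\cE(L)$.

\begin{cor}\label{cor:null}
Let $K\in\CAlg_{\F_p}$ be nullstellensatzian. Then $\pi_\star K$ embeds in some $\pi_\star\cE(L)$ and is nullstellensatzian as a DL algebra. Every non-invertible class $x\in\pi_*K$ has $x^p=0$.
\end{cor}

\begin{proof}
Choose a point $a:K\to\cE(L)$. If $a(x)=0$, then the compact algebra obtained by killing $x$ is non-zero, so $x=0$. If $x$ is not nilpotent, then $K[x^{-1}]$ is compact and non-zero, so $x$ is invertible. In a nilpotent class of $\pi_*\cE(L)$ every monomial contains some $\epsilon_j$, so its $p$-th power vanishes.

Let $B$ be a non-zero finitely presented DL algebra under $\pi_\star K$, and let $K'$ be the compact $K$-algebra with the same generators and relations. Any marking of $B$ restricts to a marking of $\pi_*K$ whose kernel is the nilradical. By \ref{rmk:rescale} we may assume that this is the marking of $a$. By \ref{prop:cofree} the map $\pi_\star a$ then extends to $B$, so $a$ extends to $K'$. Hence $K'\ne0$, and a retraction $K'\to K$ induces a retraction $B\to\pi_\star K$.
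\end{proof}

\begin{rmk}\label{rmk:null}
Nullstellensatzians cannot replace $\cE(L)$ in \ref{thm:A}. Let $u,v$ be the polynomial generators of the cohomology of $C_p\times C_p$. Take $R=L^{h(C_p\times C_p)}[u^{-1}]$ and $X=R/(v-cu)\ne0$ with $c\notin\F_p$. If $X$ survived in a nullstellensatzian, then $v-cu$ would be nilpotent there. By the Cartan formula so would $Q^0(v-cu)=v-c^pu$, and hence so would $u$.
\end{rmk}

\subsection{Thick subcategories}

\begin{cor}\label{cor:thick}
Let $X$ and $Y$ be compact modules over $R\in\CAlg_{\F_p}$. Then $Y$ lies in the thick subcategory generated by $X$ if and only if every point annihilating $X$ annihilates $Y$.
\end{cor}

\begin{proof}
Apply \ref{thm:A} to the $R_X$-module $Y\otimes_RR_X$.
\end{proof}

To deduce \ref{thm:C} we show that points are determined by their markings. The input is a flatness theorem of Bhatt--Lurie.

\begin{rec}[{\cite[Thm.~3.5.1]{BL}}]\label{rec:BL}
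Let $A$ be a discrete perfect $\F_p$-algebra and let $M$ be an $A$-module with a bijective frobenius semilinear endomorphism $F$. Call $M$ \emph{algebraic} if each $x\in M$ satisfies an equation $F^nx=\sum_{i<n}a_iF^ix$ with $a_i\in A$. In that case $\Tor^A_i(M,L)=0$ for all $i>0$ and all $A\to L$.
\end{rec}

\begin{prop}\label{prop:unique}
Let $\pi_*R$ be noetherian and $F$-finite. Two points of $R$ with the same marking become homotopic after enlarging $L$.
\end{prop}

\begin{proof}
We first show that $\pi_{-j}TR$, with $F=Q^0$, is algebraic over $\pi_0TR$. Let $B$ and $M$ be the parts of $(\pi_*R)[t^{\pm1}]$ in degrees $0$ and $-j$. Fix a power $q>j$ of $p$. For $b\in B$ and $x\in M$ we have
\[ Q^0(b^qx)=b^{pq}Q^0x,\qquad\gamma(b^qx)=\gamma(b)^q\gamma(x). \]
The first identity holds because $Q^i(b^q)=0$ unless $i$ is a non-negative multiple of $q$, while $Q^{-i}x=0$ for $i>j$. For the second, the left side equals $\sum_c(b_{t^c})^qx_{t^{-qc}}$. The coefficients $b_{t^c}$ and $x_{t^{-qc}}$ have degrees $2c$ and $-j-2qc$, and both are $\le0$ only if $c=0$.

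So $\theta:M\to\pi_{-j}TR$ is linear over the noetherian ring $B^q$ of $q$-th powers, and $M$ is finite over $B^q$. For $y\in\theta(M)$, the $B^q$-submodules generated by $y,Fy,\dots,F^ny$ therefore stabilize, which gives an equation for $y$. Every class of $\pi_{-j}TR$ is carried into $\theta(M)$ by a power of $F$, so this module is algebraic.

Now regard the two points as maps $TR\to L$. By \ref{thm:B} they agree on $\pi_0$, so they define two $L$-algebra maps out of $A=TR\otimes_{\pi_0TR}L$. By \ref{rec:BL} the K\"unneth spectral sequence for $A$ collapses, and $\pi_0A=L$. Hence the perfect algebra $L\otimes_AL$ is non-zero by \ref{rec:perf}(4), and it maps to some $L'$. This map is the required homotopy.
\end{proof}

\begin{proof}[Proof (of \ref{thm:C}).]
The support of a compact module $X$ is the closed set of primes $\mathfrak p$ with $X_{\mathfrak p}\ne0$. Every closed set is the support of a Koszul complex. So it suffices to show that if $\supp Y\subseteq\supp X$, then $Y$ lies in the thick subcategory generated by $X$.

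Let $a$ be a point at which $Y$ survives, and let $\mathfrak p=(g_1,\dots,g_n)$ be the kernel of its marking. Then $a$ factors through $R_{\mathfrak p}$ by \ref{rmk:rescale}, so $\mathfrak p\in\supp Y\subseteq\supp X$. By Nakayama's lemma $X_{\mathfrak p}/(g_1,\dots,g_n)\ne0$, and by \ref{thm:A} this module survives at some point $a'$ of $R_{\mathfrak p}$. No $a'(g_i)$ is invertible, so the marking of $a'$ also has kernel $\mathfrak p$.

By \ref{rmk:rescale} and \ref{prop:unique}, the points $a$ and $a'$ are homotopic after enlarging the fields and rescaling. Neither operation affects which compact modules survive (\ref{lem:nakayama}). Thus $X$ survives at $a$, and \ref{cor:thick} completes the proof.
\end{proof}

\end{document}
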